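\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Imp}{\mathsf{Imp}}

\title{Exact Local Minimizers of Constrained Nonconvex Problems\\ in Smoothed Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We design and analyze a first-order method for nonconvex constrained problems whose objective is perturbed by a small random linear term. For smooth problems with nonlinear equality constraints that satisfy a uniform constraint qualification, the method comes within distance $\epsilon$ of a strict local minimizer in time polynomial in the problem constants, the inverse noise level, and $\log(1/\epsilon)$. No error bound, strict saddle property, or second-order condition is assumed. With bounds and an $\ell_1$ regularizer, the method identifies a manifold in polynomial time and converges linearly to a nondegenerate minimizer on it. The sign conditions on the multipliers then hold to a tolerance whose inverse enters the running time polynomially. The proofs rest on a general theorem about tracking a local solution along a random path of instances that ends at the given one. That theorem also yields smoothed polynomial-time algorithms for local max-cut on arbitrary graphs and for pure Nash equilibria of congestion games.
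\end{abstract}

\noindent\textbf{Key words.} nonconvex optimization, smoothed complexity, local minimizers, manifold identification, first-order methods, local search

\smallskip
\noindent\textbf{AMS subject classifications.} 65K05, 68Q25, 68W20, 90C26, 90C30, 90C60

\section{Introduction}\label{sec:intro}
This paper concerns the problem
\begin{equation}\label{prob}
\min_{x\in\R^n}\ F_v(x):=f(x)+v^Tx+r(x)\quad\text{s.t.}\quad c(x)=0,\ \ x\in\Omega,
\end{equation}
where $f:\R^n\to\R$ and $c:\R^n\to\R^m$ are smooth and possibly nonconvex. For index sets $B_+\subseteq B\subseteq\{1,\dots,n\}$ and weights $\beta_i\ge0$, the regularizer and the bounds are
\[
r(x)=\sum_{i\in B}\beta_i|x_i|,\qquad \Omega=\{x: x_i\ge0\text{ for } i\in B_+\}.
\]
When $B=\emptyset$ we have a smooth equality-constrained problem, and when also $m=0$ an unconstrained one. The data $f$, $c$, $r$ are chosen by an adversary. The vector $v$ is random, for instance Gaussian with a small standard deviation $\sigma$. As usual in smoothed analysis \cite{ST}, the algorithm must solve the perturbed instance that it is given.

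Methods for such problems come with two kinds of guarantees. The first is global and slow: an $\epsilon$-KKT point is found in a number of iterations polynomial in $1/\epsilon$. The second is local and fast: near a nondegenerate solution, the iterates identify its structure and converge linearly or better. The second kind rests on hypotheses that cannot be checked in advance, and it does not say when the fast regime begins.

In the worst case this gap is not expected to close. It does close qualitatively for almost every $v$, since generic problems have only nondegenerate solutions \cite{SR,DIL}. Making this quantitative meets two obstacles. There can be exponentially many stationary points, so a union bound gives only exponentially small margins. Moreover, the point that a local method selects depends on $v$, so the method could be led to a badly conditioned one.

We overcome both obstacles as follows. The algorithm samples a short random walk of linear terms that \emph{ends} at $v$, and it follows a local solution along the walk. At a nearly degenerate point, the next increment of the walk creates an unusually large opportunity for descent. A martingale identity limits the total descent, so such points are visited rarely. Finally, the given $v$ is statistically close to a typical point of the walk.

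\subsection{Related work}
Our starting point is the proximal-gradient method of Curtis, Qu, and Robinson \cite{CQR}, which extends \cite{DQR}. Under a uniform constraint qualification it has complexity $O(\epsilon^{-2})$. Its identification results assume strict complementarity or a relative interior condition, and they give no bound on the identification time. Such bounds are available for strongly convex problems \cite{NSH}. Recent results on fast local convergence assume a second-order condition \cite{CGR} or an error bound \cite{LW,DILY}. Perturbed gradient methods find approximate second-order points \cite{GHJY,JGNKJ}, but they reach local minimizers in polynomial time only under a quantitative strict saddle assumption.

On the negative side, dimension-free worst-case bounds must be polynomial in $1/\epsilon$, whatever derivatives are used \cite{CDHS}. Computing a KKT point to exponentially small tolerance is complete for $\mathrm{PPAD}\cap\mathrm{PLS}$ \cite{FGHS}, and the unconstrained version is PLS-complete \cite{HZ}. Even recognizing a local minimizer is co-NP-hard \cite{MK}.

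The discrete counterpart has been studied intensively. Local max-cut is PLS-complete \cite{SY}, although approximate local optima are easy to find \cite{OPS}. The smoothed complexity of the FLIP method is polynomial on complete graphs \cite{ABPW}. On arbitrary graphs, the bounds known to us are quasi-polynomial \cite{ER,CGVYZ}. For congestion games, a smoothed approximation scheme is given in \cite{Gia}.

Several ingredients of our method have precedents. Random linear terms are known to isolate \emph{global} optima \cite{BV}. Following a solution along a random path of instances is familiar from polynomial system solving \cite{BC}. Our martingale identity is related to the analysis of perturbed leaders in online learning \cite{KV,DLN}. Our basic step is the composite step of \cite{CQR,DQR}, restricted to a manifold, and we detect low curvature by a power-method argument in the spirit of \cite{JGNKJ}. To our knowledge, Theorem~\ref{thm:track} and the resulting polynomial bounds are new.

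\subsection{Contributions}
\begin{itemize}
\item We prove a tracking theorem that applies to every descent procedure on a bounded set (Theorem~\ref{thm:track}). It produces, for the given $v$, a point that the procedure cannot improve much even after $v$ is perturbed again.
\item For $B=\emptyset$, we show that a first-order method converges to an exact strict local minimizer, with polynomial bounds on its curvature, on the time to reach its basin, and on the linear rate (Corollary~\ref{cor:exact}). The dependence on the accuracy thus drops from a power of $1/\epsilon$ to $\log(1/\epsilon)$.
\item For general $B$, we bound the identification time by a polynomial, without assuming strict complementarity (Theorem~\ref{thm:main}). Feasibility, stationarity on the identified manifold, and second-order sufficiency hold exactly at the limit. Here we fall short of a fully exact result: the multiplier sign conditions hold to a tolerance $\tau$, and the time is polynomial in $1/\tau$.
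\item We find exact local optima of finite local search problems with perturbed linear costs in smoothed polynomial time (Theorem~\ref{thm:finite}). This includes local max-cut on every graph.
\end{itemize}
The degrees of the polynomials in the continuous case are large, and we make no claim of practical efficiency.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:alg} states the method and our assumptions. Section~\ref{sec:steps} collects properties of the basic step, Section~\ref{sec:analysis} contains the analysis, and Section~\ref{sec:conc} lists open questions.

\section{Preliminaries}\label{sec:prelim}
Norms are Euclidean or the induced operator norms, and $e_i$ is the $i$th unit vector. We write $J$ for the Jacobian of $c$ and $J_\Ical$ for its columns indexed by $\Ical$. The range of the pseudoinverse $J_\Ical^+$ lies in $\R^\Ical$, which we regard as a coordinate subspace of $\R^n$. We use exact real arithmetic and exact Gaussian samples. An \emph{evaluation} consists of computing $f$, $\nabla f$, $c$, $J$ at one point, together with $O(n^3)$ arithmetic operations.

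We begin with the noise model.

\begin{definition}
A random vector $v$ is \emph{$\sigma$-spread} if, for every $h\in\R^n$, the total variation distance between the laws of $v$ and $v+h$ is at most $\|h\|/\sigma$.
\end{definition}

A Gaussian vector with any mean and covariance $\sigma^2I$ is $\sigma$-spread. If the coordinates of $v$ are independent with unimodal densities bounded by $\phi$, then shifting coordinate $i$ by $h_i$ costs at most $\phi|h_i|$ in total variation. Such a vector is therefore $1/(\phi\sqrt n)$-spread. Our algorithms never use the mean of $v$.

Next we describe the structure of a point $x\in\Omega$. Its free set is $\Ical(x):=\{i: i\notin B\text{ or }x_i\ne0\}$, and its manifold is
\[
\Mcal(x):=\{z:\operatorname{sign}z_i=\operatorname{sign}x_i\text{ for all }i\in B\}.
\]
On $\Mcal(x)$ we have $r(z)=q(x)^Tz$, where $q_i(x)=\beta_i\operatorname{sign}x_i$ for $i\in B$ and $q_i(x)=0$ otherwise. Let $\Tcal(x):=\{u\in\R^{\Ical(x)}:J(x)u=0\}$. The signs that a zero variable may take are $\Sigma_i:=\{1\}$ for $i\in B_+$ and $\Sigma_i:=\{-1,1\}$ for $i\in B\setminus B_+$.

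\begin{definition}\label{def:min}
A feasible point $x$ is a \emph{$(\gamma,\tau)$-minimizer} of \eqref{prob} if there is $y\in\R^m$ such that, with $\ell:=\nabla f(x)+v+q(x)+J(x)^Ty$,
\begin{itemize}
\item[(a)] $\ell_i=0$ for all $i\in\Ical(x)$;
\item[(b)] $u^T\big(\nabla^2f(x)+\sum_jy_j\nabla^2c_j(x)\big)u\ge\gamma\|u\|^2$ for all $u\in\Tcal(x)$;
\item[(c)] $\varsigma\ell_i+\beta_i\ge-\tau$ for all $i\notin\Ical(x)$ and $\varsigma\in\Sigma_i$.
\end{itemize}
\end{definition}

Suppose that $\gamma>0$ and that all left-hand sides in (c) are positive, as holds vacuously when $B=\emptyset$. Then $x$ is a strict local minimizer. Indeed, once the signs of the zero variables are prescribed, $r$ is linear near $x$, and (a)--(c) are the classical second-order sufficient conditions with strict complementarity.

\section{Algorithm Framework}\label{sec:alg}
The outer loop, Algorithm~\ref{alg:track}, makes sense in an abstract setting. Let $\Xcal$ be a set of states with bounded maps $\varphi:\Xcal\to\R$ and $\pi:\Xcal\to\R^n$, and define the cost
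\begin{equation}\label{eq:abstract}
\Phi_w(x):=\varphi(x)+w^T\pi(x).
\end{equation}
An \emph{improvement map} is a map $\Imp:\Xcal\times\R^n\to\Xcal$ whose gain
\[
G(x,w):=\Phi_w(x)-\Phi_w(\Imp(x,w))
\]
is always nonnegative. All maps are assumed measurable.

\begin{algorithm}[ht]
\caption{Tracking along a random path that ends at $v$}\label{alg:track}
\begin{algorithmic}[1]
\State \textbf{Input:} $v\in\R^n$, $x_0\in\Xcal$, an integer $N\ge1$, and $\omega>0$
\State set $s\gets\omega/\sqrt N$
\State draw $t$ uniformly from $\{0,\dots,N-1\}$ and $\xi_1,\dots,\xi_N$ from $\mathcal N(0,I)$, all independently
\State set $w_k\gets v-s\sum_{j=k+1}^t\xi_j$ for $k=0,\dots,t$ \Comment{$w_t=v$}
\For{$k=1,\dots,t$}
\State set $x_k\gets\Imp(x_{k-1},w_k)$
\EndFor
\State return $\bar x\gets x_t$
\end{algorithmic}
\end{algorithm}

We now specialize to \eqref{prob}. For constants $D\ge1$, $V>0$, and $L\ge\max\{D,V\}+1$, let
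\[
\Xcal:=\{x\in\Omega:\|x\|\le D+1,\ \|c(x)\|\le1/L\},\qquad \Ecal(x):=\{i:i\notin B\text{ or }|x_i|>1/L\}.
\]

\begin{assumption}\label{ass}
The vector $v$ is $\sigma$-spread with $\sigma\le1$ and $\E\|v\|\le V$, a feasible $x_0\in\Xcal$ is given, and the following hold.
\begin{itemize}
\item[(i)] On the ball $\|x\|\le D+2$, the first and second derivatives of $f$ and $c$ have norm at most $L$, and the second derivatives are $L$-Lipschitz. Also $\|\beta\|\le L$.
\item[(ii)] For all $x\in\Xcal$, the matrix $J_{\Ecal(x)}(x)$ has full row rank and $\|J_{\Ecal(x)}(x)^+\|\le L$.
\item[(iii)] If $x\in\Xcal$, $\|w\|\le V+1$, and $F_w(x)\le F_w(x_0)+2$, then $\|x\|\le D$.
\end{itemize}
\end{assumption}

Part (ii) is a uniform linear independence constraint qualification. It resembles the one behind the complexity result of \cite{CQR}, but it is imposed on the nearly feasible set and it also counts the kinks of $r$. Part (iii) holds if the nearly feasible set is bounded or if $f$ grows superlinearly. Nothing is assumed about the stationary points of \eqref{prob}.

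Fix a failure probability $\delta\in(0,1]$ and a tolerance $\tau\in(0,1]$, with $\tau=1$ if $B=\emptyset$. The parameters of the method are
\begin{equation}\label{eq:par}
\begin{gathered}
\rho:=128L^5,\qquad b:=\frac{\tau}{16\rho L^5},\qquad \lambda:=\frac{\tau b}{4n},\qquad a:=\frac{\lambda}{4\rho L},\qquad \alpha:=\frac{a}{24L},\\
\omega:=\frac{\delta\sigma}{2\sqrt n},\qquad K:=\frac{260L^4}{\delta\omega^2},\qquad M:=\Big\lceil\frac{6000K}{\alpha}\Big\rceil,\qquad \gamma:=\frac1{2\alpha M}.
\end{gathered}
\end{equation}
Note that $\lambda n\le1$, $a\le1/(4L^2)$, $\alpha\le1/(2\rho L)$, and $\gamma\ge1/(12002K)$. The cost is the merit function
\[
\Phi_w(x):=F_w(x)+\rho\|c(x)\|+\lambda\,|B\cap\Ical(x)|,
\]
which has the form \eqref{eq:abstract} with $\pi(x)=x$. Its last term discourages tiny nonzero variables.

To define the basic step, fix $x\in\Xcal$ and write $\Ical=\Ical(x)$ and $q=q(x)$. For $z\in\R^\Ical$ such that $J_\Ical(z)$ has full row rank, and with all derivatives taken in $\R^\Ical$, set
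\begin{align*}
P(z)&:=I-J_\Ical(z)^+J_\Ical(z), & y_w(z)&:=-(J_\Ical(z)^+)^T(\nabla f(z)+w+q)_\Ical,\\
g_w(z)&:=P(z)(\nabla f(z)+w+q)_\Ical, & H_w(z)&:=\nabla^2f(z)+\textstyle\sum_j[y_w(z)]_j\nabla^2c_j(z).
\end{align*}
The matrix $H_w$ is used only in the analysis. The \emph{manifold step} is
\begin{equation}\label{eq:step}
S_w(z):=z-J_\Ical(z)^+c(z)-\alpha g_w(z).
\end{equation}
It is the proximal-gradient step on $\Mcal(x)$ subject to the linearized constraints: $S_w(z)-z$ minimizes $(\nabla f(z)+w+q)^Td+\|d\|^2/(2\alpha)$ over $d\in\R^\Ical$ with $c(z)+J(z)d=0$.

The map $\Imp(x,w)$ forms the following candidates, where $J=J(x)$ and $\Ecal=\Ecal(x)$:
\begin{enumerate}
\item the points $x$ and $x_0$;
\item the normal point $x-J_\Ecal^+c(x)$;
\item the zeroing points $x-x_ie_i$ for $i\in B\cap\Ical$;
\item the entering points $x+b\varsigma(e_i-J_\Ecal^+Je_i)$ for $i\notin\Ical$ and $\varsigma\in\Sigma_i$;
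\item the points $z_{j+1}=S_w(z_j)$ for $0\le j<M$, where $z_0=x$, stopping if one leaves $\Xcal\cap\Mcal(x)$.
\end{enumerate}
Among the candidates in $\Xcal$, it returns the first with the least value of $\Phi_w$. This takes at most $M+2n+3$ evaluations. The complete method is Algorithm~\ref{alg:main}.

\begin{algorithm}[ht]
\caption{Method for problem \eqref{prob}}\label{alg:main}
\begin{algorithmic}[1]
\State compute $\bar x$ by Algorithm~\ref{alg:track}, using the map $\Imp$ above
\State set $\hat x_0\gets\bar x$, and define $S_v$ by \eqref{eq:step} with $\Ical=\Ical(\bar x)$ and $q=q(\bar x)$
\For{$k=0,1,2,\dots$}
\State set $\hat x_{k+1}\gets S_v(\hat x_k)$ (stop if this is undefined)
\EndFor
\end{algorithmic}
\end{algorithm}

Let $\Lambda:=n+L+1/\sigma+1/\delta$. In Sections~\ref{sec:steps}, \ref{sec:stable}, and~\ref{sec:ident}, Assumption~\ref{ass} is in force and $O(\cdot)$ hides factors that are bounded by a fixed power of $\Lambda/\tau$. All parameters in \eqref{eq:par} and their inverses are $O(1)$, and none depends on $N$ or $s$. We say that \emph{$s$ is small} if $s\le(\tau/\Lambda)^{p_0}$ for a sufficiently large absolute constant $p_0$.

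\section{Preliminary Properties of the Manifold Step}\label{sec:steps}
Throughout this section, $x\in\Xcal$ is fixed and $\|w\|\le L$. Thus $F_w$ is $3L$-Lipschitz on the ball in Assumption~\ref{ass}(i). Our first lemma computes the derivatives of $g_w$ and $S_w$.

\begin{lemma}\label{lem:der}
On $\{z\in\R^\Ical:\|z-x\|\le a/2\}$ we have $\|J_\Ical(z)^+\|\le2L$. The maps $P$, $y_w$, $g_w$, $H_w$, and $Dg_w$ are bounded by $O(1)$ and are $O(1)$-Lipschitz in $(z,w)$. Moreover,
\begin{align}
Dg_w(z)&=P(z)H_w(z)+O(\|g_w(z)\|),\label{eq:Dg}\\
DS_w(z)&=P(z)-\alpha P(z)H_w(z)+O(\|g_w(z)\|+\|c(z)\|).\label{eq:DS}
\end{align}
\end{lemma}
\begin{proof}
Since $\Ecal(x)\subseteq\Ical$ and $J$ is $L$-Lipschitz, the least singular value of $J_\Ical(z)$ is at least $1/L-La/2\ge1/(2L)$. The bounds and Lipschitz properties now follow from $J_\Ical^+=J_\Ical^T(J_\Ical J_\Ical^T)^{-1}$ and Assumption~\ref{ass}(i).

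We have $g_w=(\nabla f+w+q)_\Ical+J_\Ical^Ty_w$. Hence $Dg_w=H_w+J_\Ical^TDy_w$, and so $P\,Dg_w=PH_w$. Differentiating $J_\Ical g_w=0$ gives $J_\Ical Dg_w=O(\|g_w\|)$, so that $(I-P)Dg_w=O(\|g_w\|)$. This proves \eqref{eq:Dg}. Finally, $D(J_\Ical^+c)=I-P+O(\|c\|)$, which gives \eqref{eq:DS}.
\end{proof}

The next lemma shows that the step decreases the merit function when $x$ has no tiny nonzero variables.

\begin{lemma}\label{lem:descent}
Suppose that $\|x\|\le D$ and $|x_i|>a$ for all $i\in B\cap\Ical$. Let $z\in\R^\Ical$ satisfy $\|z-x\|\le a/4$ and $\|c(z)\|\le a/(16L)$. Then $z^+:=S_w(z)$ lies in $\Xcal\cap\Mcal(x)$, satisfies $\|c(z^+)\|\le a/(16L)$, and
\[
\Phi_w(z)-\Phi_w(z^+)\ge\tfrac\alpha2\|g_w(z)\|^2+\|c(z)\|.
\]
\end{lemma}
\begin{proof}
Write $d=z^+-z$, $g=g_w(z)$, and $c=c(z)$. Then $\|d\|\le2L\|c\|+3L\alpha\le a/4$. Hence $\|z^+-x\|\le a/2$, and both $z$ and $z^+$ lie in $\Mcal(x)$. Since $c+J(z)d=0$, we get $\|c(z^+)\|\le\frac L2\|d\|^2\le a/(16L)$. In particular, $z^+\in\Xcal$.

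The two parts of $d$ are orthogonal, so $\|d\|^2\le4L^2\|c\|^2+\alpha^2\|g\|^2$. On $\Mcal(x)$ the regularizer is linear and the last term of $\Phi_w$ is constant. Therefore
\[
\Phi_w(z^+)-\Phi_w(z)\le-\alpha\|g\|^2+(6L^2-\rho)\|c\|+\rho L\big(4L^2\|c\|^2+\alpha^2\|g\|^2\big).
\]
The claim follows from $\rho L\alpha\le1/2$, $4L^3\|c\|\le1/4$, and $\frac34\rho\ge6L^2+1$.
\end{proof}

\section{Analysis}\label{sec:analysis}
We first analyze Algorithm~\ref{alg:track} in the abstract setting. We then apply the result to \eqref{prob} and to finite problems.

\subsection{Analysis of the tracking loop}
The key quantity is the expected gain after one further step of the walk,
\[
\Gamma(x,w):=\E_{\xi\sim\mathcal N(0,I)}\,G(x,w+s\xi).
\]
The following theorem shows that it is small at the output, for the given vector $v$.

\begin{theorem}\label{thm:track}
In the setting \eqref{eq:abstract}, suppose that $\sup\varphi-\inf\varphi\le\Delta$ and $\|\pi(x)\|\le R$ on $\Xcal$. Let $v$ be $\sigma$-spread with $\E\|v\|\le V$, and set $\bar\Delta:=\Delta+R(2V+\omega\sqrt n)$. For every improvement map and every $\theta>0$, the output of Algorithm~\ref{alg:track} satisfies
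\[
\Prob\big(\Gamma(\bar x,v)\ge\theta\big)\le\frac{\bar\Delta}{N\theta}+\frac{\omega\sqrt n}{\sigma}.
\]
The probability is over $v$ and the random choices of the algorithm.
\end{theorem}
\begin{proof}
Consider first an auxiliary experiment. Draw $w_0$ from the law of $v$, independently of $t$ and $\xi_1,\dots,\xi_N$. For $1\le k\le N$, set $w_k=w_{k-1}+s\xi_k$ and $x_k=\Imp(x_{k-1},w_k)$. Then
\[
\Phi_{w_k}(x_k)-\Phi_{w_{k-1}}(x_{k-1})=s\,\xi_k^T\pi(x_{k-1})-G(x_{k-1},w_k).
\]
The vector $\xi_k$ is independent of $(x_{k-1},w_{k-1})$. Hence the first term on the right has mean zero, and $\E\,G(x_{k-1},w_k)=\E\,\Gamma(x_{k-1},w_{k-1})$. Summing over $k$ gives
\[
\sum_{k=0}^{N-1}\E\,\Gamma(x_k,w_k)=\E\big[\Phi_{w_0}(x_0)-\Phi_{w_N}(x_N)\big]\le\Delta+R\,\big(\E\|w_0\|+\E\|w_N\|\big)\le\bar\Delta,
\]
where we used $\E\|w_N-w_0\|\le s\sqrt{Nn}=\omega\sqrt n$. The index $t$ is uniform and independent, and $\Gamma\ge0$. By Markov's inequality, the event $\Gamma(x_t,w_t)\ge\theta$ has probability at most $\bar\Delta/(N\theta)$ in the auxiliary experiment.

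In Algorithm~\ref{alg:track}, the pair $(x_t,w_t)=(\bar x,v)$ is the same function of $(w_0,t,\xi_1,\dots,\xi_N)$ as in the auxiliary experiment. The only difference is that now $w_0=v-h$, where $h=s\sum_{j\le t}\xi_j$. Conditional on $(t,\xi_1,\dots,\xi_N)$, the two laws of $w_0$ are therefore within total variation distance $\|h\|/\sigma$. So the two probabilities of the event differ by at most $\E\|h\|/\sigma\le\omega\sqrt n/\sigma$.
\end{proof}

Since $Ns^2=\omega^2$, the theorem says that $\Gamma(\bar x,v)$ is typically at most a multiple of $s^2$. The multiple does not depend on $s$, so we remain free to make $s$ as small as we need.

\subsection{Points with small expected gain}\label{sec:stable}
We return to problem \eqref{prob}. The next lemma is deterministic. It shows that a point with expected gain of order $s^2$ is nearly stationary and has positive curvature.

\begin{lemma}\label{lem:stable}
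Let $s$ be small, $x\in\Xcal$, $\|v\|\le V$, and $\Gamma(x,v)<Ks^2$. Then the following hold.
\begin{itemize}
\item[(i)] $\|x\|\le D$ and $\|c(x)\|=O(s^2)$.
\item[(ii)] $|x_i|>a$ for all $i\in B\cap\Ical(x)$.
\item[(iii)] $\|g_v(x)\|=O(s)$.
\item[(iv)] $u^TH_v(x)u\ge\gamma\|u\|^2$ for all $u\in\Tcal(x)$.
\item[(v)] With $\ell:=\nabla f(x)+v+q(x)+J(x)^Ty_v(x)$, we have $\varsigma\ell_i+\beta_i\ge-\tau/2-O(s)$ for all $i\notin\Ical(x)$ and $\varsigma\in\Sigma_i$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $P=P(x)$, $H=H_v(x)$, and $G_0=100Ks^2$. If $\Tcal(x)\ne\{0\}$, let $\mu$ be the least eigenvalue of $PHP$ on $\Tcal(x)$, with unit eigenvector $u\in\Tcal(x)$. If $\Tcal(x)=\{0\}$, then (iv) is vacuous and all statements about $u$ should be ignored.

Let $w=v+s\xi$ with $\xi\sim\mathcal N(0,I)$. By Markov's inequality, each of the events $G(x,w)>G_0$ and $\|\xi\|>10\sqrt n$ has probability at most $1/100$. Also $u^Tg_w(x)=u^Tg_v(x)+s\,u^T\xi$, so the event $|u^Tg_w(x)|<s/2$ has probability at most $1/\sqrt{2\pi}$. These bounds sum to less than one. We may therefore fix $w$ such that
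\begin{equation}\label{eq:w}
G(x,w)\le G_0,\qquad \|w-v\|\le10\sqrt n\,s\le1,\qquad |u^Tg_w(x)|\ge s/2.
\end{equation}
In particular, no candidate in $\Xcal$ decreases $\Phi_w$ by more than $G_0$, and $G_0\le1$.

\emph{Proof of (i).} The candidate $x_0$ and the bound $\lambda n\le1$ give
\[
F_w(x)+\rho\|c(x)\|\le F_w(x_0)+2.
\]
By Assumption~\ref{ass}(iii), both $x$ and $x_0$ have norm at most $D$. Hence $\rho\|c(x)\|\le6LD+2\le8L^2$, that is, $\|c(x)\|\le1/(16L^3)$.

The normal point is at distance at most $L\|c(x)\|<1/L$ from $x$, and it differs from $x$ only in the coordinates $\Ecal(x)$. It therefore lies in $\Mcal(x)$. Its constraint violation is at most $\frac12L^3\|c(x)\|^2\le\|c(x)\|/32$, so it lies in $\Xcal$. It decreases $\Phi_w$ by at least $(\frac{31}{32}\rho-3L^2)\|c(x)\|\ge\|c(x)\|$. Thus $\|c(x)\|\le G_0$.

\emph{Proof of (ii).} Suppose that $0<|x_i|\le a$ for some $i\in B$. The point $x-x_ie_i$ has constraint violation at most $G_0+La\le1/L$, so it lies in $\Xcal$. It decreases $\Phi_w$ by at least $\lambda-(3L+\rho L)a\ge\lambda/2$. This exceeds $G_0$ because $s$ is small, a contradiction.

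\emph{Proof of (iii).} Let $z_j$ be the manifold steps from $z_0=x$, and put $g_j=g_w(z_j)$ and $c_j=c(z_j)$. The point $z_0$ satisfies the hypotheses of Lemma~\ref{lem:descent}. Suppose that $z_0,\dots,z_j$ satisfy them, where $j<M$. Then $z_{j+1}$ is a candidate in $\Xcal$, and summing the decreases gives
\begin{equation}\label{eq:sum}
\sum_{i=0}^{j}\Big(\tfrac\alpha2\|g_i\|^2+\|c_i\|\Big)\le\Phi_w(x)-\Phi_w(z_{j+1})\le G_0.
\end{equation}
Consequently $\|z_{j+1}-x\|\le M(2LG_0+\sqrt{2\alpha G_0})=O(s)$, which is at most $a/4$. So $z_{j+1}$ satisfies the hypotheses as well. By induction, \eqref{eq:sum} holds for all $j<M$, and for these $j$ we have
\begin{equation}\label{eq:sizes}
\|g_j\|=O(s),\qquad \|c_j\|=O(s^2),\qquad \|z_{j+1}-x\|=O(s).
\end{equation}
The case $j=0$ and \eqref{eq:w} give (iii).

\emph{Proof of (iv).} We have $g_j=P(z_j)g_j$ and $P(z_j)=P+O(s)$. Thus \eqref{eq:sizes} gives $z_{j+1}-z_j=-\alpha Pg_j+O(s^2)$. By Lemma~\ref{lem:der}, $Dg_w(z_j)=PH+O(s)$, and a Taylor expansion yields $g_{j+1}=g_j-\alpha PHPg_j+O(s^2)$. Hence
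\[
u^Tg_{j+1}=(1-\alpha\mu)\,u^Tg_j+O(s^2)\qquad(0\le j<M).
\]
Suppose that $\mu<\gamma$. Then $|u^Tg_{j+1}|\ge(1-\alpha\gamma)|u^Tg_j|-O(s^2)$, whatever the sign of $\mu$. Since $\alpha\gamma M=1/2$ and $M=O(1)$, it follows from \eqref{eq:w} that
\[
|u^Tg_j|\ge\tfrac12\cdot\tfrac s2-O(s^2)\ge\tfrac s5\qquad(0\le j<M).
\]
The left side of \eqref{eq:sum} with $j=M-1$ is then at least $\alpha Ms^2/50\ge120Ks^2>G_0$. This contradiction shows that $\mu\ge\gamma$.

\emph{Proof of (v).} Let $d=\varsigma(e_i-J_\Ecal^+Je_i)$, so that $Jd=0$ and $\|d\|\le2L^2$. Since $2L^2b<1/L$, the variables in $B\cap\Ecal(x)$ keep their signs at $x+bd$. Also $\|c(x+bd)\|\le\|c(x)\|+2L^5b^2\le1/L$. Hence the entering point lies in $\Xcal$, and
\begin{align*}
-G_0\le\Phi_w(x+bd)-\Phi_w(x)&\le b\big((\nabla f(x)+w+q)^Td+\beta_i\big)+4\rho L^5b^2+\lambda\\
&\le b\big((\nabla f(x)+w+q)^Td+\beta_i+\tau/2\big).
\end{align*}
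We have $Jd=0$, $\|w-v\|=O(s)$, and $\ell_\Ical=g_v(x)=O(s)$. Therefore
\[
(\nabla f(x)+w+q)^Td=\ell^Td+O(s)=\varsigma\ell_i+O(s).
\]
Dividing the previous inequality by $b$ proves (v).
\end{proof}

\subsection{Manifold identification and convergence}\label{sec:ident}
We next show that such a point lies in the basin of an exact solution on its manifold.

\begin{lemma}\label{lem:contract}
Under the hypotheses of Lemma~\ref{lem:stable}, there is a $(\gamma/2,\tau)$-minimizer $x_*\in\Mcal(x)$ with $|[x_*]_i|\ge a/2$ for all $i\in B\cap\Ical(x)$. For all $k\ge0$, the $k$-fold iterate $S_v^k(x)$ lies in $\Mcal(x)$ and satisfies
\[
\|S_v^k(x)-x_*\|\le\big(1-\tfrac1{4M}\big)^k.
\]
\end{lemma}
\begin{proof}
Keep the notation $P$ and $H$. On $\R^\Ical$ use the norm $|h|:=\|Ph\|+\|(I-P)h\|$, which satisfies $\|h\|\le|h|\le2\|h\|$. We have $\|H\|\le L+L\|y_v(x)\|\le4L^3$, so $\alpha\|H\|\le1/2$. Also $\alpha\gamma\le1/2$. The vector $(P-\alpha PH)h$ lies in $\Tcal(x)$, and Lemma~\ref{lem:stable}(iv) gives
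\[
|(P-\alpha PH)h|\le\|(P-\alpha PHP)h\|+\alpha\|H\|\,\|(I-P)h\|\le(1-\alpha\gamma)|h|.
\]

Let $U:=\{z\in\R^\Ical:|z-x|\le\sqrt s\}$. Since $s$ is small, $\sqrt s\le a/2$, and so $U\subseteq\Mcal(x)$ by Lemma~\ref{lem:stable}(ii). On $U$, both $\|g_v\|$ and $\|c\|$ are $O(\sqrt s)$. Thus \eqref{eq:DS} gives $DS_v=P-\alpha PH+O(\sqrt s)$. It follows that $S_v$ is Lipschitz on $U$ in the norm $|\cdot|$ with constant $1-\alpha\gamma/2=1-1/(4M)$. Moreover, $|S_v(x)-x|=O(s)\le\sqrt s/(4M)$. Hence $S_v$ is a contraction of $U$ into itself, and its iterates converge to a fixed point $x_*\in U$ at the stated rate.

The two parts of the step \eqref{eq:step} are orthogonal, so $c(x_*)=0$ and $g_v(x_*)=0$. This is feasibility together with Definition~\ref{def:min}(a), for $y=y_v(x_*)$. By Lemma~\ref{lem:der}, the values of $P$, $H_v$, and $y_v$ at $x_*$ differ from those at $x$ by $O(\sqrt s)$. Since $s$ is small, parts (ii), (iv), and (v) of Lemma~\ref{lem:stable} give the remaining claims.
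\end{proof}

We can now state the main result for problem \eqref{prob}.

\begin{theorem}\label{thm:main}
There is an absolute constant $p$ with the following property. Let Assumption~\ref{ass} hold, let $\delta,\tau\in(0,1]$, and set $\eta:=(\tau/\Lambda)^p$. Run Algorithm~\ref{alg:main} with the parameters \eqref{eq:par} and $N=\lceil(\Lambda/\tau)^{2p_0}\rceil$. Then $\bar x$ is computed with at most $1/\eta$ evaluations. With probability at least $1-\delta-\Prob(\|v\|>V)$, there is a point $x_*$ such that the following hold.
\begin{itemize}
\item[(i)] $x_*$ is a $(\Lambda^{-p},\tau)$-minimizer of \eqref{prob}, and its nonzero entries in $B$ have magnitude at least $\eta$.
\item[(ii)] $\hat x_k\in\Mcal(x_*)$ for every $k\ge0$.
\item[(iii)] $\|\hat x_k-x_*\|\le(1-\eta)^k$ for every $k\ge0$.
\end{itemize}
\end{theorem}
\begin{proof}
Since $\omega\le1$, the choice of $N$ makes $s=\omega/\sqrt N$ small. The number of evaluations is at most $N(M+2n+3)=O(1)$.

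We apply Theorem~\ref{thm:track} with $\varphi=\Phi_0$ and $R=L$. The function $f+r$ is $2L$-Lipschitz and $\Xcal$ has diameter at most $2L$, so we may take $\Delta=4L^2+1+\rho/L$. As $2V+\omega\sqrt n\le2L$ and $L\ge2$, we get $\bar\Delta\le130L^4$. Taking $\theta=Ks^2$ and using $Ns^2=\omega^2$, we obtain
\[
\Prob\big(\Gamma(\bar x,v)\ge Ks^2\big)\le\frac{130L^4}{K\omega^2}+\frac{\omega\sqrt n}{\sigma}=\delta.
\]
Outside this event and the event $\|v\|>V$, Lemma~\ref{lem:contract} applies to $\bar x$. For $p$ large enough, $a/2$ and $1/(4M)$ are at least $\eta$. Finally, $\gamma/2\ge1/(24004K)\ge\Lambda^{-p}$, because $K$ does not depend on $\tau$.
\end{proof}

The following corollary records when the limit is an exact local minimizer. Its hypotheses are those of Theorem~\ref{thm:main}.

\begin{corollary}\label{cor:exact}
On the event in Theorem~\ref{thm:main}, the following hold.
\begin{itemize}
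\item[(i)] If $B=\emptyset$, then $x_*$ is a strict local minimizer of \eqref{prob}, and its reduced Hessian has least eigenvalue at least $\Lambda^{-p}$. For every $\epsilon\in(0,1)$, the method is within distance $\epsilon$ of $x_*$ after at most
\[
\Lambda^{p}\big(2+\log(1/\epsilon)\big)
\]
evaluations.
\item[(ii)] In general, $x_*$ is a strict local minimizer, with strict complementarity, of the problem obtained from \eqref{prob} by increasing $\beta_i$ by $2\tau$ for each $i\in B$ with $[x_*]_i=0$.
\item[(iii)] If no quantity $\varsigma\ell_i+\beta_i$ in Definition~\ref{def:min}(c) lies in $[-\tau,0]$ at $x_*$, then $x_*$ is a strict local minimizer of \eqref{prob} itself.
\end{itemize}
\end{corollary}
\begin{proof}
In each case, Definition~\ref{def:min}(a)--(b) hold and the left-hand sides in (c) are positive or absent. The observation after that definition applies. The count in (i) follows from Theorem~\ref{thm:main}(iii) with $\tau=1$.
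\end{proof}

\subsection{Finite local search problems}
When the states are discrete, a tie between neighbors produces an expected gain of order $s$, far above $s^2$. Theorem~\ref{thm:track} then gives exact solutions directly.

Let $\Xcal$ be finite, let $\pi$ take values in $\mathbb Z^n$, and let each state have a list of neighbors. Let $\Imp(x,w)$ return a state of least cost $\Phi_w$ among $x$ and its neighbors.

\begin{theorem}\label{thm:finite}
Let $\Delta$, $R$, $V$, and $\sigma\le1$ be as in Theorem~\ref{thm:track}, and let $\delta\in(0,1]$. Run Algorithm~\ref{alg:track} from any state with
\[
\omega=\frac{\delta\sigma}{2\sqrt n},\qquad N=\Big\lceil\frac{101\,n\,\big(\Delta+R(2V+1)\big)^2}{\delta^4\sigma^2}\Big\rceil.
\]
With probability at least $1-\delta$, every neighbor $x'$ of $\bar x$ with $\pi(x')\ne\pi(\bar x)$ satisfies $\Phi_v(x')>\Phi_v(\bar x)$.
\end{theorem}
\begin{proof}
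Suppose that $x$ has a neighbor $x'$ with $h:=\pi(x)-\pi(x')\ne0$ and $\Phi_v(x')\le\Phi_v(x)$. Then $G(x,v+s\xi)\ge\max\{s\,\xi^Th,0\}$. Since $\|h\|\ge1$, this gives $\Gamma(x,v)\ge s/\sqrt{2\pi}$. We apply Theorem~\ref{thm:track} with $\theta=s/\sqrt{2\pi}$. The probability that $\bar x$ has such a neighbor is at most $\sqrt{2\pi}\,\bar\Delta/(\omega\sqrt N)+\delta/2$. This is at most $\delta$, because $\bar\Delta\le\Delta+R(2V+1)$ and $32\pi<101$.
\end{proof}

The conclusion can be checked by inspecting the neighbors. Running the algorithm with $\delta=1/2,1/4,\dots$ until the check succeeds therefore gives a method that is always correct and terminates almost surely. For every $\delta$, it takes $O(N)$ steps with probability at least $1-\delta$, with $N$ as in the theorem. This is smoothed polynomial time in the sense of \cite{BV}.

\begin{corollary}\label{cor:finite}
The following problems can be solved exactly in smoothed polynomial time.
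\begin{itemize}
\item[(i)] Local max-cut on an arbitrary graph with spread edge weights. If there are $n$ edges, with independent weights in $[-1,1]$ having unimodal densities bounded by $\phi$, then $O(\phi^2n^4/\delta^4)$ steps suffice with probability $1-\delta$.
\item[(ii)] Finding a pure Nash equilibrium of a congestion game with explicitly listed strategies, when the table of resource costs is spread.
\item[(iii)] Finding a strict local minimizer of $f(x)+v^Tx$ over $[0,1]^n$, when $v$ is spread and $f$ is continuously differentiable, polynomially bounded, and concave in each variable separately.
\end{itemize}
\end{corollary}
\begin{proof}
For (i), let $\pi(x)$ be the incidence vector of the cut $x$, let $v$ be the negated weights, and take $\varphi=0$. The neighbors of a cut are obtained by moving one vertex. In the stated case, $R=V=\sqrt n$ and $\sigma=\min\{1,1/(\phi\sqrt n)\}$.

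For (ii), let $v_{e,k}$ be the cost of resource $e$ under load $k$. Let $\pi_{e,k}(x)$ indicate that the load of $e$ in the profile $x$ is at least $k$. Then $v^T\pi(x)$ is Rosenthal's potential \cite{Ros}, whose local minima under unilateral deviations are the pure equilibria. In both (i) and (ii), neighbors with equal $\pi$ have equal cost.

For (iii), let the states be the vertices of the box, with $\varphi=f$, $\pi(x)=x$, and adjacent vertices as neighbors. By concavity, $(\nabla f(\bar x)+v)^Td\ge\Phi_v(\bar x+d)-\Phi_v(\bar x)>0$ for each edge direction $d$ at $\bar x$. Hence $\bar x$ is a strict local minimizer.
\end{proof}

Part (i) concerns Algorithm~\ref{alg:track} and does not bound the running time of FLIP on fixed weights. The cited bounds for FLIP also allow arbitrary bounded densities, whereas we need spread ones.

\section{Conclusion}\label{sec:conc}
After a small random linear perturbation, a first-order method reaches the region of fast local convergence of a nonconvex constrained problem in polynomial time. For smooth equality-constrained problems its limit is an exact strict local minimizer, and the same tracking theorem solves finite local search problems exactly. Two questions remain open. The first is whether the dependence on $1/\tau$ in Theorem~\ref{thm:main} can be made logarithmic. A multiplier that crosses its threshold changes the optimal value only to second order, so our bound on the gain does not detect it. The second is whether perturbing the right-hand side of the constraints can replace Assumption~\ref{ass}(ii).

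\end{document}
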